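\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\haus}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\bC}{\mathbf C}
\newcommand{\cS}{\mathcal S}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Min-max with an arbitrary boundary]{Min-max minimal hypersurfaces\\ with an arbitrary prescribed boundary}
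\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the min-max theory for hypersurfaces with a fixed boundary $\gamma$ needs no convexity along $\gamma$. In every dimension the min-max hypersurface is smooth up to $\gamma$ as an immersion and has no self-intersections away from $\gamma$. As a consequence, any $\gamma\subset\RR^{n+1}$ which bounds two strictly stable oriented minimal hypersurfaces bounds a third minimal hypersurface. The main step is a boundary regularity and compactness theorem for stable minimal hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about a question of White, recorded in \cite{DR}:
\begin{itemize}
\item[(Q)] if a closed $(n-1)$-dimensional submanifold $\gamma\subset\RR^{n+1}$ bounds two strictly stable embedded minimal hypersurfaces, must it bound a third minimal hypersurface?
\end{itemize}
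For $n=2$, parametric methods \cite{MT,Sh,JS} produce unstable solutions of Plateau's problem, which may have branch points and self-intersections. De Lellis and Ramic \cite{DR} built a min-max theory for embedded hypersurfaces with boundary, based on \cite{Pitts,SS,DT}. They answered (Q) when $\gamma$ lies on the boundary of a strictly convex set and the two given hypersurfaces meet only along $\gamma$ and enclose a region. Montezuma \cite{Mon} removed the hypothesis on the two hypersurfaces, and Marques, Montezuma and Neves \cite{MMN} proved Morse inequalities. All these works keep the convexity. For free boundaries it was removed by Li and Zhou \cite{LZ}. We remove it for fixed boundaries.

Convexity confines the hypersurfaces, near $\gamma$, to a wedge of total angle less than $\pi$. In such a wedge stable hypersurfaces satisfy a curvature estimate, due to White and proved in \cite{DR}. Without the wedge the estimate is false. Half of Enneper's surface is bounded by a line and minimizes area \cite{WhE}, and its blow-downs converge to a plane with multiplicity $2$ on one side of the line and $1$ on the other. For area minimizers, the step from convex boundaries \cite{All2} to arbitrary ones is the theorem of Hardt and Simon \cite{HS} (see \cite{Ste} for manifolds). Min-max requires a counterpart for hypersurfaces which are only stable. The closest result we know is P\'erez's classification \cite{Per} of the oriented stable embedded surfaces in $\RR^3$ with quadratic area growth that are bounded by a line. Theorem \ref{t:reg} below gives the counterpart in all dimensions.

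Several ideas are borrowed. The use of the angle around the boundary, and of a Hopf lemma to merge tangent sheets, comes from \cite{All2,HS}. The integral condition behind our Hopf lemma is familiar from minimal thinness in potential theory \cite{Bur}. Testing stability with functions of the normal goes back to \cite{SS} (see also \cite{SZ}), and turning a sign of $\nu\cdot e$ into an integral bound is in the spirit of \cite{CSV}. The form of Theorem \ref{t:reg} and the induction on the density are modelled on \cite{Wic}.

\section{Main statements}

Let $(\M,g)$ be a smooth compact oriented Riemannian manifold of dimension $n+1\ge3$, and let $\gamma\subset\M$ be a smooth closed oriented embedded submanifold of dimension $n-1$.

\begin{assumption}\label{a:main}
$\partial\M$ is empty or strictly mean convex. Each component of $\gamma$ lies either in $\Int\M=\M\setminus\partial\M$ or in a strictly convex component of $\partial\M$.
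\end{assumption}

Nothing is required of the components in $\Int\M$. The setting of \cite{DR} is the case where $\partial\M$ is strictly convex and $\gamma\subset\partial\M$. We use the same families as \cite{DR}.

\begin{definition}\label{d:fam}
A \emph{surface spanning $\gamma$} is a closed set $\Gamma\subset\M$ of finite area which, outside a finite set, is a smooth oriented embedded hypersurface with oriented boundary $\gamma$. Let $\PP$ be a compact manifold, possibly with boundary. A \emph{family} is a collection $\{\Gamma_t\}_{t\in\PP}$ of such surfaces such that, as $t\to t_0$:
\begin{itemize}
\item $\haus^n(\Gamma_t)\to\haus^n(\Gamma_{t_0})$, and $\Gamma_t$ eventually lies in any given neighborhood of $\Gamma_{t_0}$;
\item $\Gamma_t\to\Gamma_{t_0}$ locally smoothly, with orientation, away from the finite set of $\Gamma_{t_0}$.
\end{itemize}
A homotopy is a family over $\PP\times[0,1]$ which does not depend on the second variable over $\partial\PP$. For a set $X$ of families which is closed under homotopy, put
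\[
m_0(X)=\inf_{X}\max_{t\in\PP}\haus^n(\Gamma_t),\qquad bM_0(X)=\sup_X\sup_{t\in\partial\PP}\haus^n(\Gamma_t).
\]
A \emph{min-max sequence} is a sequence of slices, with areas tending to $m_0(X)$, of families whose maximal areas tend to $m_0(X)$.
\end{definition}

We write $|\Sigma|$ for the multiplicity one varifold of $\Sigma$.

\begin{definition}\label{d:reg}
A varifold $V$ is \emph{regular at $p\in\gamma$} if $V=|\Sigma|+k|S|$ near $p$. Here $\Sigma$ is a smooth embedded minimal hypersurface with boundary $\gamma$, and $k\ge0$ is an integer. If $k\ge1$, then $S$ is a smooth embedded minimal hypersurface without boundary through $p$, and one of the following holds:
\begin{itemize}
\item[(T)] $\Sigma\subset S$ (a \emph{two-sided point});
\item[(C)] $\Sigma\cap S\subset\gamma$ and $T_p\Sigma\cap T_pS=T_p\gamma$ (a \emph{contact point}).
\end{itemize}
\end{definition}

So exactly one sheet ends on $\gamma$. A second sheet may touch $\gamma$, but it does not cross the first one.

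\begin{theorem}\label{t:main}
Under Assumption \ref{a:main}, let $X$ be closed under homotopy, with $m_0(X)>bM_0(X)$. Then some min-max sequence converges as varifolds to $V=\sum_{i}c_i|\Gamma_i|$, where the $c_i$ are positive integers and:
\begin{itemize}
\item[(a)] the $\Gamma_i$ are finitely many disjoint connected embedded minimal hypersurfaces in $\Int\M\setminus\gamma$;
\item[(b)] the singular set $\spt V\setminus(\gamma\cup\bigcup_i\Gamma_i)$ is a compact subset of $\Int\M\setminus\gamma$ of dimension at most $n-7$ (empty if $n\le6$);
\item[(c)] $V$ is regular at every point of $\gamma$, with $k=0$ on $\gamma\cap\partial\M$.
\end{itemize}
\end{theorem}

\begin{corol}\label{c:pass}
Under Assumption \ref{a:main}, let $\Sigma_0,\Sigma_1\subset\Int\M$ be distinct, homologous, smooth, compact, oriented, embedded, strictly stable minimal hypersurfaces with oriented boundary $\gamma$. Then there is a $V$ satisfying {\rm(a)--(c)} whose mass exceeds the areas of both.
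\end{corol}

\begin{corol}\label{c:Q}
Let $\gamma\subset\RR^{n+1}$ be the oriented boundary of two distinct smooth, compact, oriented, embedded, strictly stable minimal hypersurfaces.
\begin{itemize}
\item[(i)] $\gamma$ bounds a third minimal hypersurface $V$, of larger area, satisfying {\rm(a)--(c)}.
\item[(ii)] If $\gamma$ is connected, $V$ is the multiplicity one image of a minimal immersion of a connected manifold with boundary $\gamma$, compact if $n\le6$. The immersion is injective, except that interior points may be mapped to $\gamma$.
\item[(iii)] If $n\le6$ and $\gamma$ is connected and lies outside a fixed meagre set in the $C^\infty$ topology, then $V$ is a smooth compact embedded hypersurface with boundary $\gamma$.
\end{itemize}
\end{corol}

These results rest on a local theorem. Let $U\subset\Int\M$ be open.

\begin{definition}\label{d:adm}
An integral $n$-varifold $V$ in $U$ is \emph{admissible} if:
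\begin{itemize}
\item[(A1)] $\|V\|(\gamma)=0$ and $V$ is stationary in $U\setminus\gamma$;
\item[(A2)] outside a relatively closed set of dimension at most $n-7$, the set $\spt V\setminus\gamma$ is a smooth embedded stable minimal hypersurface $\Reg=\Reg(V)$;
\item[(A3)] there is an integer rectifiable current $T$ with $\partial T=\cur\gamma$ in $U$ and $\|T\|\le\|V\|$.
\end{itemize}
An \emph{open book} is a finite sum of half-hyperplanes, its \emph{pages}, with a common boundary. Pages are counted with multiplicity. The book is \emph{standard} if it equals $|H|+k|P|$, where $H$ is a half-hyperplane, $P\supset\partial H$ is a hyperplane, and $k\ge0$.
\end{definition}

\begin{theorem}\label{t:reg}
Let $V_j$ be admissible in $U$, with locally uniformly bounded masses. Assume that at $\haus^{n-1}$-a.e.\ $p\in\gamma\cap U$ each $V_j$ has a tangent cone which is a standard book with boundary $T_p\gamma$. Then a subsequence converges to an admissible varifold which is regular at every point of $\gamma\cap U$. In particular, each $V_j$ is regular at every point of $\gamma\cap U$.
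\end{theorem}

\begin{remark}
Two-sided points cannot be excluded. If $\gamma$ consists of two concentric, equally oriented spheres in a hyperplane of $\RR^{n+1}$, every compactly supported admissible $V$ lies in that hyperplane and covers the inner disk at least twice. Contact points cannot be excluded in Theorem \ref{t:reg}: take a half-hyperplane and a disjoint, nonparallel hyperplane which moves towards its boundary. We do not know whether a better choice of $V$ in Corollary \ref{c:Q} avoids contact points for \emph{every} $\gamma$.
\end{remark}

\section{Notation and outline of the paper}

\subsection{Outline of the paper}
In Section \ref{s:angle} we show that boundary tangent cones of admissible varifolds are unique open books, and that different sheets have different limiting pages. Section \ref{s:bern} contains a Bernstein theorem for books with three pages. In Section \ref{s:select} we find blow-ups along which the pages almost do not turn. Theorem \ref{t:reg} is proved in Section \ref{s:reg}, Theorem \ref{t:main} in Section \ref{s:minmax}, and the corollaries in Section \ref{s:final}.

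\subsection{Notation}
We use charts $x=(y,z)\in\RR^{n-1}\times\RR^2$ in which $\gamma$ is $\ell=\{z=0\}$. Let $(r,\theta)$ be the polar coordinates of $z$, with unit vectors $e_r,e_\theta$, and let $\pi(x)=(y,r)\in\HH=\RR^{n-1}\times(0,\infty)$. Balls, integrals, the unit normal $\nu$ and the tangential gradient $\nabla$ on $\Reg$ refer to the Euclidean metric $g_0$ of the chart. Integrals over subsets of $\RR^{n+1}$ are taken against $\|V\|$ unless we say otherwise. We denote by $\nu'$ the projection of $\nu$ onto $\ell$, and put
\[
\tau=r|\nabla\theta|=\sqrt{1-(\nu\cdot e_\theta)^2},\qquad\text{so that}\quad |z\cdot\nu|\le r\tau,\quad|x\cdot\nu|\le|x|\tau .
\]
An admissible $V$ in $B_{10}$ is \emph{normalized} if $\|V\|(B_{10})\le\Lambda$, $g(0)=g_0$, and $\varepsilon:=\|g-g_0\|_{C^5}$ is below a small dimensional constant. Positive constants $C,c$ depend on $n$ and $\Lambda$. An admissible $V$ in $(\RR^{n+1},g_0)$ is \emph{entire} if $\sup_RR^{-n}\|V\|(B_R)<\infty$.

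We fix a smooth nonincreasing $\psi$ with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$, and let $\chi(t)=-\psi'(t)/t$. We also fix a smooth nondecreasing $\eta$ with $\eta=0$ on $[0,2]$ and $\eta=1$ on $[3,\infty]$.

\subsection{Known results}
We use the following facts throughout.

\smallskip
(F1) \emph{Allard \cite[\S\S3--4]{All2}, applied after an isometric embedding.} Let $V$ be integral and satisfy (A1). Then $\delta V$ is a measure on $\gamma$, normal to $\gamma$, with locally bounded density with respect to $\haus^{n-1}$. The monotonicity formula holds at points of $\gamma$, and the density $\Theta$ is upper semicontinuous along $\gamma$. If $\Theta(V,p)=\frac12$, then $V$ is regular at $p$ with $k=0$. For normalized $V$, monotonicity gives $\|V\|(B_\rho(x))\le C\rho^n$ for balls in $B_9$, and
\begin{equation}\label{e:mon}
\|V\|(B_\rho\cap\{r<\sigma\})\le C\sigma\rho^{n-1}\quad(\rho\le8),\qquad\int_{B_5}\frac{|x\cdot\nu|^2}{|x|^{n+2}}\le C .
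\end{equation}

(F2) \emph{Schoen and Simon \cite{SS}.} Stable minimal hypersurfaces with bounded area and singular sets of dimension at most $n-7$ subconverge to a hypersurface of the same kind. The convergence is smooth, possibly with several sheets, near every smooth point of the limit. Together with \eqref{e:mon} and the compactness of integral currents, this shows that admissible varifolds with bounded mass subconverge to an admissible one. The metrics may vary, provided they converge.

\smallskip
(F3) The singular set has zero $2$-capacity. Hence it can be ignored when integrating by parts or using stability, and the second fundamental form $A$ is locally in $L^2$ away from $\gamma$. Every union of components of $\Reg$ satisfies (A1). Comparing $g$ with $g_0$, for Lipschitz vector fields $Y$ on $\Reg$ with compact support in the complement of $\ell$ we have
\begin{equation}\label{e:fv}
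\Big|\int\operatorname{div}_\Reg Y\Big|\le C\int|g-g_0||\nabla Y|+|Dg||Y| .
\end{equation}
By \eqref{e:mon}, the support may meet $\ell$ if $|Y|/r+|\nabla Y|\le C(1+\log^2r)$.

\section{Boundary behavior of admissible varifolds}\label{s:angle}

\subsection{The angle function}
Let $T$ be an integer rectifiable current with $\partial T=\cur\ell$ in a ball. The difference between $T$ and the page $\{\theta=0\}$ is the boundary of an integer valued $BV$ function. Adding $\pm2\pi$ times this function to $\theta\in(0,2\pi)$, with the sign which cancels the jump at $\{\theta=0\}$, we obtain a \emph{real valued} $BV$ function $\Phi_T$. Locally off $\ell$,
\[
\Phi_T=\theta-2\pi u,\qquad u\ \text{integer valued},\qquad|Du|=\|T\| .
\]
Let $V$ be admissible and $T$ as in (A3). On $\Reg$ we define $\vartheta$ to be the larger of the two traces of $\Phi_T$. It is a single valued smooth function, locally equal to a branch of $\theta$.

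\begin{lemma}\label{l:angle}
Let $V$ be normalized. Then $\Reg$ is two-sided, and $\spt V$ meets every circle $\pi^{-1}(y,r)$ in $B_{10}$. For each $\rho\le5$ there is $c_\rho\in\RR$ with
\begin{equation}\label{e:log}
|\vartheta-c_\rho|\le C\log(2\rho/r)\qquad\text{on }\Reg\cap B_\rho .
\end{equation}
\end{lemma}

\begin{proof}
The map $(\pi,\vartheta)$ lifts $\Reg$ to the universal cover of $B_{10}\setminus\ell$. Removing the preimage of the singular set leaves this cover simply connected, and the lift is properly embedded in what remains. Hence it is two-sided. On a circle missing $\spt V$, the function $\Phi_T$ would be a continuous branch of $\theta$, which is impossible.

Let $x\in B_5\setminus\ell$ and $B=B_{r(x)/4}(x)$, and write $\Phi_T=\theta-2\pi u$ in $B$. By the constancy theorem, the boundary of each set $\{u>k\}$, $k\in\ZZ$, is a union of components of $\Reg\cap B$. It is therefore stationary, and has area at least $c\,r(x)^n$ if it meets $\frac12B$. These areas add up to $\|T\|(B)\le Cr(x)^n$. So the oscillation of $\Phi_T$ on $\frac12B$ is at most $C$. A chain of $C\log(2\rho/r(x))$ such balls joins $x\in B_\rho$ to a fixed point with $r=\rho/2$.
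\end{proof}

\begin{propos}\label{p:energy}
If $V$ is normalized, then $\int_{B_2}\tau^2|x|^{-n}\le C$.
\end{propos}

\begin{proof}
For $\rho\le5$ and $a\in\RR$ let $F=(\vartheta-a)^2$, evaluate $\psi,\chi$ at $t=|x|/\rho$, and put
\[
I(\rho,a)=\rho^{-n-2}\int Fr^2\chi,\qquad J(\rho)=\min_aI(\rho,a).
\]
Since $\spt V$ meets every circle and $\pi$ is $1$-Lipschitz, $\rho^{-n-2}\int r^2\chi\ge c$. By \eqref{e:log}, $0\le J\le C$ and the minimizing $a$ satisfies $|a-c_\rho|\le C$. Fix this $a$. Then $J'=\partial_\rho I$, and $Fr\le C\rho$ on $B_\rho$.

The Killing field $re_\theta$ has tangential part $r^2\nabla\vartheta$. Thus \eqref{e:fv} with $Y=2(\vartheta-a)\psi\,re_\theta$ gives
\[
2\int\psi\tau^2=\rho^{-2}\int\chi r^2\,x\cdot\nabla F+O(\varepsilon\rho^{n+1}).
\]
With $Y=Fr^2\chi\,x$ it gives
\[
\int\chi r^2\,x\cdot\nabla F+\int Fr^2\big((n+2)\chi+t\chi'\big)
=\int F\Big(2\chi\,(z\cdot\nu)(x\cdot\nu)+r^2t\chi'\frac{(x\cdot\nu)^2}{|x|^2}\Big)+O(\varepsilon\rho^{n+3}).
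\]
The second integral on the left is $-\rho^{n+3}J'$. The integrand on the right is bounded by $CFr\tau|x\cdot\nu|\le C\rho\tau|x\cdot\nu|$. Therefore
\[
\rho J'(\rho)\ge2\rho^{-n}\int_{B_{\rho/2}}\tau^2-C\int_{B_\rho\setminus B_{\rho/2}}\frac{\tau|x\cdot\nu|}{|x|^{n+1}}-C\varepsilon\rho .
\]
Integrate against $d\rho/\rho$ over $(\sigma,5)$ and let $E_\sigma=\int_{B_2\setminus B_\sigma}\tau^2|x|^{-n}$. The annuli $B_\sigma\setminus B_{\sigma/2}$ and $B_5\setminus B_2$ contribute at most $C$ to the error. Cauchy--Schwarz and \eqref{e:mon} then give $E_\sigma\le C+CE_\sigma^{1/2}$. Let $\sigma\downarrow0$.
\end{proof}

If $\tau\equiv0$, each component of $\Reg$ lies in a page, and fills it up to the singular set. Hence \emph{every entire cone with vertex on $\ell$ is an open book}. This applies to tangent cones at points of $\gamma$, and to tangent cones at infinity of entire varifolds.

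\subsection{Sheets}\label{ss:sheets}
For small $\kappa>0$, let $Z_\kappa$ be the set of points of $\spt V\setminus\ell$ which are singular or satisfy $\tau\ge\kappa$. Then
\begin{equation}\label{e:eps}
\int_{B_{r(a)/2}(a)}\tau^2\ge c(\kappa)\,r(a)^n\qquad\text{for }a\in Z_\kappa\cap\overline B_5 .
\end{equation}
Otherwise, rescalings by $r(a)$ would converge to a limit with $\tau\equiv0$. This limit is a union of pieces of pages, so the convergence is smooth by (F2), contradicting $a\in Z_\kappa$.

Let $Z$ be a relatively closed subset of $\overline B_5\setminus\ell$ containing $Z_\kappa\cap\overline B_5$. Its \emph{envelope} is the $1$-Lipschitz function
\[
s(y)=\sup_{a\in Z}\big(r(a)-|y-y(a)|\big)_+ \qquad(s=0\text{ if }Z=\emptyset).
\]
Assume $s<1$ for $|y|\le 3$, and let $\Omega=\{|y|<3,\ s(y)<r<3\}$. Over $\Omega$, the restriction of $\pi$ to $\spt V$ is a proper local diffeomorphism, and $\Omega$ is contractible. So $V$ consists there of graphs $\theta=\theta_i(y,r)$, each with constant multiplicity, where
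\[
\theta_1<\dots<\theta_q<\theta_{q+1}:=\theta_1+2\pi,\qquad r|D\theta_i|\le2\kappa .
\]
We call them the \emph{sheets}, and we call $d_i=\theta_{i+1}-\theta_i$ the \emph{gaps}.

\subsection{A Hopf lemma}
In this subsection $\kappa=\kappa_0(n)$ is fixed and $Z=Z_{\kappa_0}\cap\overline B_5$.

\begin{propos}\label{p:hopf}
Let $V$ be normalized, let $0\le\rho_0<1$, and suppose that
\begin{equation}\label{e:H}
r(a)\le\tfrac1{100}\max\{|a|,\rho_0\}\qquad\text{for all }a\in Z .
\end{equation}
Then $d_i(0,\rho)\ge c\,d_i(0,1)$ for all $i$ and all $\rho\in(\rho_0,1]$.
\end{propos}

\begin{proof}
Put $e(\rho)=\rho^{-n}\int_{B_{2\rho}}\tau^2+\varepsilon\rho$. Proposition \ref{p:energy} gives $\int_0^1e(\rho)\,d\rho/\rho\le C$. Fix $\rho\in(\rho_0,1]$.

\textbf{Step 1: the region without sheets is small.} If $|y-y(a)|<r(a)$, then $|a|\le|y|+2r(a)$, and \eqref{e:H} gives $r(a)\le\frac1{50}\max\{|y|,\rho_0\}$. The same bound follows for $s(y)$. Each point of $E=\{r<3s(y)\}\cap\pi(B_\rho\setminus\ell)$ lies within $3r(a)$ of $\pi(a)$ for some $a\in Z$ with $B_{r(a)/2}(a)\subset B_{2\rho}$. Vitali's covering lemma in $\HH$ and \eqref{e:eps} give
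\begin{equation}\label{e:E}
\haus^n(E)\le C\rho^ne(\rho).
\end{equation}

\textbf{Step 2: the equations.} From now on integrals are over $\HH$. The area of a graph is $\int\mathcal L(y,r,\theta,p)$, with $p=rD\theta$. For $|p|\le1$, the function $\mathcal L-\sqrt{1+|p|^2}$ and its derivatives in $(\theta,p)$ are $O(\varepsilon|x|)$. Each sheet satisfies $\int\mathcal L_p\cdot rD\xi+\mathcal L_\theta\xi=0$. Subtracting two such equations, we find that a gap $d=d_i$ satisfies
\begin{equation}\label{e:lin}
\int(\mathbf a\,rDd+\mathbf b\,d)\cdot rD\xi+(\mathbf b\cdot rDd+\mathbf c\,d)\,\xi=0 .
\end{equation}
Here $\mathbf a$ is uniformly positive, $|\mathbf a-\mathrm{Id}|\le C(|p_i|^2+|p_{i+1}|^2+\varepsilon|x|)$ and $|\mathbf b|+|\mathbf c|\le C\varepsilon|x|$. Let $w$ be one of the functions $\log d_i$, $\theta_i$, $-\theta_i$. Interior estimates and Harnack's inequality in balls of radius $r/4$ give $r|Dw|\le C$ on $\{r\ge2s\}\cap\pi(B_2\setminus\ell)$.

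Let $\xi=\eta(r/s(y))\,\psi(|x|/\rho)$, so that $r|D\xi|\le C$. Test \eqref{e:lin} with $\xi/d$, or the equation of the sheet with $\xi$. This is allowed although the support may reach $r=0$, because all integrands stay bounded when we cut off near $r=0$. In the first case drop the nonnegative term $\int\xi r^2\mathbf aDw\cdot Dw$. Since $|p_i|\le2\tau$ on the $i$-th sheet, in both cases we obtain
\begin{equation}\label{e:super}
\int r^2Dw\cdot D\xi\ge-C\rho^ne(\rho).
\end{equation}

\textbf{Step 3: averages.} Let $w^*(y,r)=w(y,\max\{r,3s(y)\})$, so that $r|Dw^*|\le C$. Let
\[
\bar w(\rho)=c_n\rho^{-n-2}\int w^*r^2\chi(|x|/\rho),
\]
with $c_n$ chosen so that this is an average. Then
\[
\rho\bar w'(\rho)=c_n\rho^{-n-2}\int r^2\chi\,x\cdot Dw^*=-c_n\rho^{-n}\int r^2Dw^*\cdot D\big(\psi(|x|/\rho)\big).
\]
The last integrand and the one in \eqref{e:super} are bounded, and they agree almost everywhere outside $E$. By \eqref{e:E},
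\begin{equation}\label{e:avg}
\rho\,\bar w'(\rho)\le Ce(\rho).
\end{equation}
Hence $\bar w(\rho)\ge\bar w(1)-C$. The gradient bound gives $|\bar w(\rho)-w(0,\rho)|\le C$. Taking $w=\log d_i$ completes the proof.
\end{proof}

\begin{corol}\label{c:cones}
{\rm(i)} An admissible varifold has a unique tangent cone $\sum m_i|H_i|$ at each $p\in\gamma$, where the pages $H_i$ are distinct. Exactly one sheet is asymptotic to each $H_i$, and it has multiplicity $m_i$.

{\rm(ii)} An entire varifold has a unique tangent cone at infinity.
\end{corol}

\begin{proof}
All tangent cones at $p$ are books. By (F2), \eqref{e:H} holds with $\rho_0=0$ after a dilation. Inequality \eqref{e:avg} for $w=\pm\theta_i$ shows that $\bar\theta_i(\rho)$ converges as $\rho\downarrow0$. Also $\bar\theta_i(\rho)-\theta_i(0,\rho)\to0$, because the rescalings approach books smoothly away from $\ell$. So each sheet has a limiting page, and these pages are distinct by Proposition \ref{p:hopf}. For (ii), \eqref{e:H} holds in all of $\RR^{n+1}$ with some large $\rho_0$. By scaling, $\int_{\rho_0}^\infty e\,d\rho/\rho\le C$, and the same argument shows that each $\theta_i(0,\rho)$ converges as $\rho\uparrow\infty$.
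\end{proof}

\section{A Bernstein theorem}\label{s:bern}

Half of Enneper's surface has three pages at infinity, and two of them coincide. The next result shows that this coincidence is necessary.

\begin{theorem}\label{t:bern}
Let $W$ be entire, with density $\frac12$ at every point of $\ell$. Assume that its cone at infinity consists of three distinct pages of multiplicity one. Then $W$ is the sum of a page and a hyperplane parallel to $\ell$.
\end{theorem}

The proof uses the following lemma, which is proved at the end of the section. Here $S^1$ is the unit circle of $\ell^\perp$ and $L=\Delta+|A|^2$.

\begin{lemma}\label{l:b}
Let $K\subsetneq S^1$ be compact. There is $b\in C^\infty(S^n)$ with $b<0$ on $K$ such that, for all small $\sigma>0$ and on every oriented minimal hypersurface of $\RR^{n+1}$,
\[
L\big(|\nu'|+\sigma b(\nu)\big)\ge\tfrac\sigma2|A|^2\qquad\text{weakly.}
\]
\end{lemma}

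\begin{proof}[Proof of Theorem \ref{t:bern}]
We use twice the following remark. If $m(R)\ge0$ is nondecreasing, has polynomial growth, and $m(R)\le o(1)\,m(2R)$ as $R\to\infty$, then $m\equiv0$. Below, $\varphi$ is a cutoff for $B_R$ in $B_{2R}$ with $|\nabla\varphi|\le2/R$.

\textbf{Step 1: $\vartheta$ oscillates by less than $2\pi$.} A large circle $\pi^{-1}(0,R)$ crosses $\spt W$ three times. Along it $\Phi_T$ grows like $\theta$, except for three jumps. They belong to $\{0,\pm2\pi\}$ and add up to $-2\pi$. With a suitable starting point, the jumps are $(-2\pi,2\pi,-2\pi)$ or $(0,0,-2\pi)$. In both cases the three values of $\vartheta$ are the values of one branch of $\theta$ during one turn. By Corollary \ref{c:cones} they converge, as $R\to\infty$, to numbers $\alpha_1<\alpha_2<\alpha_3<\alpha_1+2\pi$.

Let $u=(\vartheta-\alpha)_+$ with $\alpha>\alpha_3$. By (F2), $r=o(R)$ on $\{u>0\}\cap B_{2R}$. Use \eqref{e:fv} with $Y=u\varphi^2re_\theta$ and with $Y=u^2\varphi^2z$, noting that $\operatorname{div}_\Reg z\ge1$. We get
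\[
\int r^2|\nabla u|^2\varphi^2\le4\int r^2u^2|\nabla\varphi|^2,\qquad\int u^2\varphi^2\le4\int r^2|\nabla(u\varphi)|^2 .
\]
Thus $\int_{B_R}u^2\le o(1)\int_{B_{2R}}u^2$. The growth is polynomial by \eqref{e:log} and \eqref{e:mon}, so $u\equiv0$. Arguing in the same way from below, $\alpha_1\le\vartheta\le\alpha_3$.

\textbf{Step 2: flatness.} By (F1), $\Reg\cup\ell$ is a smooth hypersurface with boundary. Let $\Gamma$ be its component containing $\ell$. By Step 1 we can orient $\Gamma$ so that, along $\ell$, its normal lies in
\[
K=\{e_\theta(\alpha):\alpha_1\le\alpha\le\alpha_3\}\cup\{-e_\theta(\alpha_i):i=1,2,3\}\subsetneq S^1 .
\]
Take $b$ from Lemma \ref{l:b}. For small $\sigma$ let $f=(|\nu'|+\sigma b(\nu))_+\le2$ on $\Gamma$. It vanishes wherever $\nu$ is close to $K$. So it vanishes near $\ell$, and $\haus^n(\{f>0\}\cap B_{2R})=o(R^n)$. Test the inequality of the lemma with $f\varphi^2$, and then use stability:
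\[
\int|\nabla(f\varphi)|^2-\int f^2|\nabla\varphi|^2\le\int|A|^2\big(f^2-\tfrac\sigma2f\big)\varphi^2\le\big(1-\tfrac\sigma4\big)\int|\nabla(f\varphi)|^2 .
\]
The Sobolev inequality of \cite{MS} and H\"older's inequality now give
\[
\int_{B_R}f^2\le C\,\haus^n(\{f>0\}\cap B_{2R})^{2/n}\int|\nabla(f\varphi)|^2\le o(1)\int_{B_{2R}}f^2 .
\]
So $f\equiv0$ for every small $\sigma$, which forces $\nu'\equiv0$ on $\Gamma$. Then $A$ vanishes on the directions of $\ell$, and $A=0$ by minimality. Thus $|\Gamma|$ is a page. The varifold $W-|\Gamma|$ is stationary in $\RR^{n+1}$ and has density one at infinity, so it is a hyperplane. It is parallel to $\ell$ because its blow-down is a book.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:b}]
Regard $S^1$ as the equator $\{t=0\}$ of $S^2$. Choose $b_0\in C^\infty(S^1)$ with mean value $1$ and $b_0<0$ on $K$. On the hemisphere $\{t\ge0\}$, the Dirichlet kernel of $\Delta+2$ is spanned by $t$, whose normal derivative is constant. Since $b_0-1$ has mean zero, there is $b_1$ with $(\Delta+2)(b_1-1)=0$ and $b_1=b_0$ on $S^1$. Add a large multiple of $t$ and reflect evenly. The result satisfies $(\Delta+2)b_1\ge2$ on $S^2$ in the sense of distributions. Convolution with a narrow zonal kernel gives a smooth $b_2$, even in $t$, with $(\Delta+2)b_2\ge2$ and $b_2<0$ on $K$. Since $b_2$ is even, $b(\nu)=b_2(|\nu'|,\nu-\nu')$ is smooth on $S^n$.

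Almost everywhere on $\{\nu'=0\}$ we have $\nabla\nu'=0$, hence $A=0$; put $\mathcal D=0$ there. Where $\nu'\neq0$, split the tangent space as $(\ell\cap\nu^\perp)\oplus E$. The $2$-plane $E$ is tangent to the great $2$-sphere through $\nu$ and $S^1$. Let $\mathcal D=\sum_j|Af_j|^2$, where $\{f_j\}$ is an orthonormal basis of $\ell\cap\nu^\perp$. Then $\mathcal D=|\nabla\nu'|^2-|\nabla|\nu'||^2$. Using $L\nu'=0$, compute $\Delta(|\nu'|^2+h^2)^{1/2}$ and let $h\downarrow0$. Since $|\nu'|\le1$, this gives
\[
L|\nu'|\ge\mathcal D\qquad\text{weakly.}
\]
Up to an error $O(\mathcal D^{1/2})$, $A$ is a trace-free symmetric endomorphism of $E$. Hence $A^2=\frac12|A|^2\Pi_E+O(|A|\mathcal D^{1/2})$, where $\Pi_E$ is the projection onto $E$. The trace of $\operatorname{Hess}b+b\,\mathrm{Id}$ on $E$ is $(\Delta+2)b_2\ge2$. Therefore
\[
Lb(\nu)=\langle\operatorname{Hess}b+b\,\mathrm{Id},A^2\rangle\ge|A|^2-C|A|\mathcal D^{1/2}\ge\tfrac12|A|^2-C'\mathcal D,
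\]
with constants depending on $b$. The lemma follows for $\sigma\le1/C'$.
\end{proof}

\section{Blow-ups which preserve the pages}\label{s:select}

Two books are \emph{$\alpha$-close} if their pages, counted with multiplicity, can be matched so that matched pages form angles at most $\alpha$. A \emph{weight} is a nonnegative, monotone function $\lambda$ of open sets which is superadditive on disjoint sets.

\begin{lemma}\label{l:select}
Let $V_j$ be admissible in $B_{10}$ for metrics $g_j\to g_0$, and let $V_j$ converge to a book $\bC$. Let $\lambda_j$ be weights with $\lambda_j(B_2)\to0$, and let $\alpha>0$. Along a subsequence, one of the following holds.
\begin{itemize}
\item[(a)] For each $j$, the tangent cone of $V_j$ is $\alpha$-close to $\bC$ on a subset of $\ell$ of positive measure.
\item[(b)] There are $y_j\in\ell\cap B_2$ and $\rho_j\to0$ such that the rescalings $(V_j-y_j)/\rho_j$ converge to an entire $W$. This $W$ is not a book, its cone at infinity is $\alpha$-close to $\bC$, and $\rho_j^{1-n}\lambda_j(B_{R\rho_j}(y_j))\to0$ for every $R$.
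\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is small compared with the angles between distinct pages of $\bC$. Let $\kappa\ll\alpha^2$. Let $Z^j$ be the set of points of $\spt V_j\cap\overline B_5\setminus\ell$ which lie in $Z_\kappa$, or form an angle at least $\alpha$ with every page of $\bC$. By (F2), its envelope $s=s_j$ tends to $0$ uniformly. Each sheet over $\Omega$ is connected, so it stays within $\alpha$ of a single page. The sheets near a page have the same total multiplicity as that page.

If $s(y)=0$ and $|y|<1$, the sheets reach $y$, and the tangent cone at $y$ is $\alpha$-close to $\bC$. So if (a) fails, we may assume $s>0$ a.e.\ on $\{|y|<1\}$. Call $a\in Z^j$ a \emph{peak} if $s(y(a))=r(a)$, and let $D_a=\{y:|y-y(a)|<r(a)\}$. If $s(y)>0$, the supremum defining $s(y)$ is attained at a peak $a$ with $y\in D_a$. By Vitali's lemma there is a set $\mathcal A_j$ of peaks whose disks are disjoint and meet $\{|y|<1\}$, with
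\begin{equation}\label{e:all}
\sum_{a\in\mathcal A_j}r(a)^{n-1}\ge c .
\end{equation}

\textbf{Step 1: most peaks lie in $Z_\kappa$.} Consider a sheet $\theta_i$ near the page $\{\theta=\beta\}$. For small $\sigma>0$ let
\[
\xi=\eta_\sigma\,\zeta(y)\,\psi(r),\qquad\eta_\sigma=\eta\big(r/(s(y)+\sigma)\big),
\]
where $\zeta$ is a cutoff for $\{|y|\le2\}$ in $\{|y|<3\}$. Then $\xi$ has compact support in $\Omega$, and $\int_\Omega|D\xi|\le C$. Apply \eqref{e:fv} on this sheet alone, with $Y$ equal to $\xi$ times the constant vector $e_r(\beta)$. Since $D\xi\perp e_\theta$, we have $|D\xi\cdot\nu|\le\kappa|D\xi|$. Hence
\[
\Big|\int_\Omega\partial_r\xi\,\cos(\theta_i-\beta)\Big|\le C\kappa+o(1)\qquad\text{as }j\to\infty,
\]
uniformly in $\sigma$. Now $\int_\Omega\partial_r\xi=0$, and $\theta_i\to\beta$ on the support of $\psi'$. So
\begin{equation}\label{e:flux}
\int_\Omega\zeta\,\partial_r\eta_\sigma\,\big(1-\cos(\theta_i-\beta)\big)\le C\kappa+o(1),
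\end{equation}
and the integrand is nonnegative.

Let $a\in\mathcal A_j\setminus Z_\kappa$. Near $a$ the support is a graph over $\HH$. Thus $a$ lies in the closure of a sheet, with $|\theta_i-\beta|=\alpha$ at $a$. Suppose $\sigma<r(a)$ and $|y-y(a)|<r(a)/2$. Then $\partial_r\eta_\sigma(y,\cdot)$ has integral one and is supported in $[r(a),8r(a)]$. On this support, $r|D\theta_i|\le2\kappa$ gives $|\theta_i-\beta|\ge\alpha-C\kappa\ge\alpha/2$. Sum \eqref{e:flux} over the sheets and let $\sigma\downarrow0$:
\begin{equation}\label{e:turn}
\sum_{a\in\mathcal A_j\setminus Z_\kappa}r(a)^{n-1}\le C\alpha^{-2}\big(\kappa+o(1)\big).
\end{equation}

\textbf{Step 2: choice of a peak.} Let $\varepsilon_j=\lambda_j(B_2)^{1/2}$. Call $a\in\mathcal A_j$ \emph{heavy} if $\lambda_j(B_t(y(a)))>\varepsilon_jt^{n-1}$ for some $t\in[r(a),\frac12]$. By Vitali's lemma and superadditivity, the disks of the heavy peaks have total measure at most $C\varepsilon_j$. Fix $\kappa$ so small that \eqref{e:turn} is less than half of \eqref{e:all} for large $j$. Then there is a peak $a_j\in\mathcal A_j\cap Z_\kappa$ which is not heavy.

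Let $y_j=y(a_j)$ and $\rho_j=r(a_j)$, and let $W$ be a limit of the rescalings. If $W$ were a book, (F2) would contradict $a_j\in Z_\kappa$. The rescaled sheets are defined over $\{r>1+|y|\}$, up to a distance tending to infinity, and they stay within $\alpha$ of their pages. So the cone of $W$ at infinity is $\alpha$-close to $\bC$. The last claim holds because $a_j$ is not heavy.
\end{proof}

\section{Proof of Theorem \ref{t:reg}}\label{s:reg}

Let $\cS$ be the class of admissible varifolds whose tangent cone is standard at a.e.\ boundary point. Let $\overline\cS$ be the class of varifolds which, on each relatively compact open subset of their domain, are limits of elements of $\cS$ for smoothly converging metrics. Elements of $\overline\cS$ are admissible, and $\overline\cS$ is closed under rescalings and limits. It suffices to prove the following two statements for every $N\ge1$.
\begin{itemize}
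\item[$(B_N)$] Every book in $\overline\cS$ (with metric $g_0$) with at most $N$ pages is standard.
\item[$(R_N)$] Every $V\in\overline\cS$ is regular at each $p\in\gamma$ with $\Theta(V,p)\le N/2$.
\end{itemize}
Statement $(B_1)$ is trivial, since an admissible book is nonzero. We show $(B_N)\Rightarrow(R_N)$, and then $(B_{N-1})+(R_{N-1})\Rightarrow(B_N)$.

\subsection{From standard cones to regularity}
Assume $(B_N)$, and let $V,p$ be as in $(R_N)$. The tangent cone at $p$ is $|H|+k|P|$. By upper semicontinuity, the tangent cones at nearby points of $\gamma$ are standard, with at most $2k+1$ pages. If $k=0$ we conclude by (F1), so let $k\ge1$.

Let $\Reg'$ be a union of components of $\Reg$ in a ball around $p$. By Corollary \ref{c:cones}, the tangent cone of $|\Reg'|$ at $p$ is the sum of the pages whose sheets lie in $\Reg'$, each taken once. If there is no such page, $\Reg'$ avoids a neighborhood of $p$. Indeed, a point $x\in\Reg'$ gives area at least $c\,r(x)^n$ in $B_{r(x)/2}(x)$. By monotonicity at $y(x)$, this gives area at least $c|x-p|^n$ in $B_{3|x-p|}(p)$.

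\textbf{Case 1: $H\subset P$.} There are two sheets, with multiplicities $k+1$ and $k$. The part of $\Reg$ with multiplicity $k+1$ and the part with multiplicity $k$ are unions of components. Each has one page as its tangent cone, and the rest of $\Reg$ stays away from $p$. By (F1), $V=(k+1)|\Sigma^+|+k|\Sigma^-|$ near $p$, where $\Sigma^\pm$ are smooth with boundary $\gamma$. The tangent cones near $p$ are standard, so the conormals of $\Sigma^\pm$ are opposite. Hence $S=\Sigma^+\cup\Sigma^-$ is stationary with density one, and it is smooth by \cite{All1}. This is (T).

\textbf{Case 2: $H\not\subset P$.} We claim that near $p$ we have $V=|\Gamma|+k|\Reg'|$, where $\Gamma$ and $\Reg'$ are disjoint unions of components, and:
\begin{itemize}
\item[($*$)] the tangent cones of $|\Gamma|$ and $|\Reg'|$ at $p$ are $|H|$ and $|P|$, and the tangent cone of $|\Reg'|$ at every nearby $q\in\gamma$ is zero or a hyperplane.
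\end{itemize}
Assume this for the moment. By (F1), $|\Gamma|=|\Sigma|$ with $\Sigma$ smooth up to $\gamma$. At a Lebesgue point, the density of $\delta|\Reg'|$ along $\gamma$ is given by the first variation of the tangent cone, which is zero. So $|\Reg'|$ is stationary across $\gamma$, and by \cite{All1} it is a smooth hypersurface $S$. The hypersurfaces $\Sigma$ and $S$ are transversal near $p$, so by (A2) they do not meet outside $\gamma$. This is (C).

\emph{Proof of $(*)$ for $k\ge2$.} Let $\Gamma$ and $\Reg'$ be the parts of multiplicity $1$ and $k$. The statement at $p$ is clear, and so $\Gamma$ is smooth up to $\gamma$. At $q$, the cone of $|\Reg'|$ then has at most two pages. Their number is the number of points of $\Reg'$ on a small circle linking $\gamma$ at $q$. Such circles are isotopic in the complement of $\gamma$ and of the singular set. So the parity is the same as at $p$, and there are zero or two pages. If there are two, say $H_1$ and $H_2$, then $k|H_1|+k|H_2|$ plus one more page is a standard book. As $k\ge2$, this forces $H_1\cup H_2$ to be a hyperplane.

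\emph{Proof of $(*)$ for $k=1$.} Let $\mathcal W$ be the set of limits of $(V-q_j)/\rho_j$, where $q_j\in\gamma$, $q_j\to p$ and $\rho_j\to0$. We first show that there is $c_0>0$ such that each $W\in\mathcal W$ has the form
\begin{equation}\label{e:models}
W=|H'|\qquad\text{or}\qquad W=|H'|+|P'+v|,
\end{equation}
where $H'$ is a page, $P'\supset\ell$ is a hyperplane, and their angle is at least $c_0$.

By monotonicity and $(B_N)$, the cone of $W$ at infinity has one or three pages. In the first case $W$ is a page. In the second case, let $t_j\to0$ with $t_j/\rho_j\to\infty$. Every limit of $(V-q_j)/t_j$ has constant mass ratio $\frac32$, so it is a book. By (F2), there are $R_0$ and $r_0$ such that \eqref{e:H} holds around $q_j$ between the scales $R_0\rho_j$ and $r_0$, for large $j$. (We normalize $g(q_j)$ by a linear map which preserves $\ell$ and tends to the identity.) If $r_0$ is small, the three gaps at scale $r_0$ are close to those of $|H|+|P|$. By Proposition \ref{p:hopf}, the three pages of $W$ at infinity form angles at least $c_0$, with $c_0$ independent of $W$. If $W$ has density $\frac32$ somewhere on $\ell$, it is a standard book. Otherwise it has density $\frac12$ on $\ell$, and Theorem \ref{t:bern} applies. This proves \eqref{e:models}.

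Now consider the continuous function on $\Reg$
\[
\omega(x)=r(x)^{-1}\sup\big\{\dist(x+v,\spt V):v\in T_x\Reg,\ |v|\le3r(x)\big\}.
\]
Let $x_j\to p$, and rescale by $r(x_j)$ around $y(x_j)$. Along a subsequence we get a model \eqref{e:models} and a point $x\in\ell^\perp$ on it with $|x|=1$. If $x\in P'+v$, then $\omega(x_j)\to0$. If $x\in H'$, one of the points $-x$, $-2x$ has distance at least $\frac12\sin c_0$ from $\spt W$. Thus every limit value of $\omega$ at $p$ is $0$ or at least $c_1:=\frac12\sin(c_0/2)$.

So in a small ball around $p$, the sets $\Gamma=\{\omega>c_1/2\}$ and $\Reg'=\{\omega<c_1/2\}$ partition $\Reg$ into unions of components. Let $q\in\gamma$ be close or equal to $p$, with tangent cone $|H_q|+|P_q|$. Limits of such cones belong to $\mathcal W$, so the angle between $H_q$ and $P_q$ is at least $c_0/2$. By the same computation, the sheet of $H_q$ lies in $\Gamma$, and the sheets of $P_q$ lie in $\Reg'$. In particular $\Gamma$ is smooth up to $\gamma$ near $p$. At the other points $q$ there is only one page, which then belongs to $\Gamma$. This proves $(*)$ and hence $(R_N)$.

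\subsection{Limit books are standard}
Assume $(B_{N-1})$ and $(R_{N-1})$. Suppose that $\bC\in\overline\cS$ is a book with $N$ pages which is not standard. Standard books form a closed set, so we can fix $\alpha>0$ such that no book $3\alpha$-close to $\bC$ is standard. We apply Lemma \ref{l:select} three times, obtaining entire varifolds $W_0,W_1,W_2\in\overline\cS$ which are not books and have $N$ pages at infinity. Each has density less than $N/2$ at every point of $\ell$. Otherwise it would be a cone by monotonicity, hence a book. In particular, alternative (a) of the lemma is impossible for its blow-downs.

\textbf{Step 1: a regular model.} Write $\bC=\lim V_j$ with $V_j\in\cS$, and take $\lambda_j=0$. Alternative (a) contradicts the definition of $\cS$. So we obtain $W_0$, which is regular along $\ell$ by $(R_{N-1})$.

\textbf{Step 2: a monotone model.} Let $e$ be one of the coordinate vectors of $\ell$, and let $u=\nu\cdot e$ on $\Reg(W_0)$. By regularity, $A$ is locally in $L^2$ up to $\ell$, and $u\to0$ at $\ell$. Let $Q(f,h)=\int\nabla f\cdot\nabla h-|A|^2fh$ and $Q(f)=Q(f,f)$, with integrals against $\haus^n$. For $\sigma>0$ the function $u_\sigma=(|u|-\sigma)_+$ vanishes near $\ell$. Since $Lu=0$, for any cutoff $\varphi$ we have
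\[
Q(u_\sigma\varphi)=\int u_\sigma^2|\nabla\varphi|^2+\sigma\int|A|^2u_\sigma\varphi^2 .
\]
Let $h\in C_c^\infty(\Reg)$, with $\varphi=1$ on $\spt h$. Stability gives $Q(u_\sigma\varphi+h)\ge0$. Letting $\sigma\downarrow0$,
\begin{equation}\label{e:gain}
-2Q(|u|,h)-Q(h)\le\int u^2|\nabla\varphi|^2 .
\end{equation}
Define a weight by
\[
\lambda(O)=\sum_e\ \sup\big\{-2Q(|\nu\cdot e|,h)-Q(h):h\in C_c^\infty(\Reg\cap O)\big\}.
\]
Let $\lambda_j$ be this weight for a sequence of blow-downs of $W_0$. They converge to a book, so \eqref{e:gain} gives $\lambda_j(B_2)\le C\int_{B_3}|\nu'|^2\to0$. Lemma \ref{l:select} yields $W_1$.

The weight scales like the $(n-2)$-th power of length. So the weights of the rescalings converging to $W_1$ tend to zero on every ball. Let $h\in C_c^\infty(\Reg(W_1))$ have small support, and transplant it to one of the graphs which converge smoothly there. In the limit, $-2Q(|u|,h)-Q(h)\le0$ on $W_1$. Replacing $h$ by $th$ and letting $t\to0^\pm$ gives $Q(|u|,h)=0$. Thus $L|u|=0$. By the strong maximum principle, \emph{$\nu\cdot e$ does not change sign on any component of $\Reg(W_1)$}.

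\textbf{Step 3: an invariant model.} On blow-downs of $W_1$ take $\lambda_j(O)=\int_{\Reg\cap O}|\nu'|/r\,d\haus^n$. Let $d\hat y$ be the wedge product of the $n-2$ differentials $dy_i$ other than the one dual to $e$. On an oriented component $\Gamma$,
\[
\frac{\nu\cdot e}r\,d\haus^n=\pm\,d\vartheta\wedge dr\wedge d\hat y
\]
with a constant sign. Let $\zeta(y)$ be a cutoff for $\{|y|\le2\}$ in $\{|y|<3\}$. Let $\varphi\in C_c^\infty((0,\sigma))$ with $0\le\varphi\le1$ and $\sigma<\frac12$. Step 2 and Stokes' theorem give
\[
\int_\Gamma\zeta\,\varphi(r)\frac{|\nu\cdot e|}r=\Big|\int_\Gamma(\vartheta-c_5)\,\varphi(r)\,d\zeta\wedge dr\wedge d\hat y\Big|\le C\int_{\Gamma\cap B_5\cap\{r<\sigma\}}|\vartheta-c_5| ,
\]
with $c_5$ as in \eqref{e:log}. Let $\varphi\uparrow1$ and sum over $\Gamma$ and $e$. By \eqref{e:log} and \eqref{e:mon},
\[
\lambda_j(B_2)\le C\sigma\log(1/\sigma)+\sigma^{-1}\int_{B_2}|\nu'| .
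\]
Hence $\lambda_j(B_2)\to0$, and Lemma \ref{l:select} yields $W_2$. This weight scales like the $(n-1)$-th power of length, so $\nu'\equiv0$ on $\Reg(W_2)$.

\textbf{Step 4: conclusion.} By minimality, $W_2$ is flat. So it is the sum of a book $\bC'$ and finitely many hyperplanes disjoint from $\ell$. There is at least one such hyperplane, since $W_2$ is not a book. Thus $\bC'$ has fewer than $N$ pages. It is the tangent cone of $W_2$ at $0$, so $\bC'=|H|+k|P|$ by $(B_{N-1})$. By (A2), the hyperplanes are parallel to each other, and also to $P$ if $k\ge1$. Therefore the cone of $W_2$ at infinity is standard. But it is $3\alpha$-close to $\bC$, a contradiction. This proves $(B_N)$ and Theorem \ref{t:reg}. \qed

\section{Replacements and proof of Theorem \ref{t:main}}\label{s:minmax}

\subsection{The almost minimizing varifold}
We take the existence part of the theory from \cite{DR,DT}.

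\begin{propos}\label{p:DR}
In the setting of Theorem \ref{t:main} there is a min-max sequence $\Gamma^j\to V$ such that:
\begin{itemize}
\item[(i)] $\delta V(Y)\ge0$ for all $Y$ which vanish on $\gamma$ and point weakly inwards along $\partial\M$;
\item[(ii)] in $\Int\M\setminus\gamma$, $V$ is an embedded minimal hypersurface with integer multiplicities and singular set of dimension at most $n-7$.
\end{itemize}
Moreover, there are $\delta_j\downarrow0$ and, for each $p\in\Int\M$, a radius $r_p>0$ with the following property. Let $An\subset\subset B_{r_p}(p)$ be an annulus centered at $p$. Let $\mathcal F_j$ be the class of surfaces reached from $\Gamma^j$ by a one-parameter family which is fixed outside $An$ and has areas at most $\haus^n(\Gamma^j)+\delta_j$. Let $\{\Gamma^{j,l}\}_l$ minimize area in $\mathcal F_j$. Then, along subsequences, $\Gamma^{j,l}\to V^j$ and $V^j\to V'$, where:
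\begin{itemize}
\item[(iii)] $V^j$ is stationary and stable in $An$ for vector fields vanishing on $\gamma$;
\item[(iv)] $V'=V$ outside $\overline{An}$, and $V'$ satisfies {\rm(i)} and {\rm(ii)};
\item[(v)] for each $j$, each point of $An$ is the center of a ball $B$ such that, for large $l$, every surface spanning $\gamma$ which equals $\Gamma^{j,l}$ outside $B$ and has smaller area belongs to $\mathcal F_j$.
\end{itemize}
\end{propos}

These are the conclusions of the pull-tight procedure, the Almgren--Pitts combinatorial lemma, the interior regularity theorem and the homotopic Plateau problem in \cite{DR}. They are stated there for $\gamma\subset\partial\M$ with $\partial\M$ convex. Neither hypothesis enters the proofs of the statements above, for the following reason. Statement (ii) is local in $\Int\M\setminus\gamma$. In the other proofs, surfaces are modified near $\gamma$ by three operations only:
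\begin{itemize}
\item flows of vector fields which vanish on $\gamma$;
\item convex combinations of normal graphs which vanish on $\gamma$ (the freezing lemma);
\item radial deformations in a chart where $\gamma$ is a linear subspace (the proof of (v)).
\end{itemize}
Each preserves the boundary condition wherever $\gamma$ lies. The proof of (v) also uses the bound $\|V^j\|(B_\rho)\le C\rho^n$, which follows from (F1) once $\|V^j\|(\gamma\cap An)=0$. As in \cite{DR}, any varifold stationary for fields vanishing on $\gamma$ gives no mass to $\gamma$. To see this, test with $\zeta\,\psi(r/\sigma)z$, where $\zeta\ge0$ is a cutoff. The tangential divergence is bounded, tends to $0$ off $\gamma$ as $\sigma\downarrow0$, and is at least $\zeta/2$ on $\gamma$.

\subsection{Smoothing currents along $\gamma$}\label{ss:adapted}
One step of the construction in \cite{DR} does use $\gamma\subset\partial\M$, namely the approximation of currents by smooth surfaces. We replace it by an argument with circle valued maps, in the spirit of \cite{ABL}.

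Replace $\gamma$ by its unit normal bundle; that is, use $(y,r,\theta)$, with $r\ge0$, as coordinates near $\gamma$. Orient $\theta$ so that the pages, cooriented by $d\theta$, have boundary $\gamma$. A map $v$ into $\RR/\ZZ$ is \emph{adapted} if it is smooth in these coordinates and, on each circle at $r=0$, has degree one and satisfies $\partial_\theta v>0$. We record three elementary facts.
\begin{itemize}
\item A regular level set of an adapted map is a smooth oriented embedded hypersurface with boundary $\gamma$. Indeed, near $\gamma$ it is a smooth graph $\theta=\theta(y,r)$.
\item If $v$ and $v+h$ are adapted, with $h$ real valued, then so is $v+\zeta h$ for each smooth $\zeta:\M\to[0,1]$.
\item A smooth oriented embedded $\Gamma$ with boundary $\gamma$ is the regular level $\{v_\Gamma=\frac12\}$ of an adapted map which vanishes away from $\Gamma$. To construct it, take a map rising from $0$ to $1$ across a thin neighborhood of $\Gamma$, and patch it near $\gamma$ with $\frac12+(\theta-\theta_\Gamma(y,r))/2\pi$.
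\end{itemize}

\begin{lemma}\label{l:smooth}
Let $B\subset\Int\M$ be a coordinate ball centered on $\gamma$, and let $\Gamma$ span $\gamma$. Let $T$ be an integral current with $\partial T=\cur\gamma$ and $\spt(T-\cur\Gamma)\subset B$. For each $\sigma>0$ there is a surface spanning $\gamma$, equal to $\Gamma$ outside $B$, with area at most $\mathbf M(T)+\sigma$.
\end{lemma}

\begin{proof}
In this proof norms refer to $g$. Choose a concentric ball $B'\subset\subset B$ with $\|T\|(\partial B')=0$, and a shell $O\supset\partial B'$ in which $\Gamma$ is smooth and $T=\cur\Gamma$. We have $|d\theta-D\Phi_T|=2\pi\|T\|$ and $d\theta\in L^1$. Let $\Phi_m$ be mollifications of $\Phi_T$. The maps $v_m=(\theta-\Phi_m)/2\pi$ are adapted, and $|dv_m|\rightharpoonup\|T\|$ as measures.

In $O$ let $v_m'=h_m\circ v_\Gamma$. Here $h_m$ is an orientation preserving diffeomorphism of the circle which fixes $\frac12$ and maps $[\frac12-\frac1m,\frac12+\frac1m]$ onto $[\frac1m,1-\frac1m]$. By the coarea formula we can choose $h_m$ so that $|dv'_m|\rightharpoonup\|T\|$ in $O$. Let $f_m\in(-\frac12,\frac12]$ represent $v'_m$. Then $v'_m=(\theta-\Phi'_m)/2\pi$, where $\Phi'_m=\Phi_T-2\pi f_m$ is smooth in polar coordinates and tends to $\Phi_T$ in $L^1$.

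Take $\zeta\in C_c^\infty(B';[0,1])$ equal to $1$ near $B'\setminus O$. The map $v=(\theta-\zeta\Phi_m-(1-\zeta)\Phi'_m)/2\pi$ is adapted, and $\int_{B'}|dv|\le\|T\|(B')+o(1)$. By the coarea formula and Sard's theorem, some regular level $t\in[\frac1m,1-\frac1m]$ has area at most $\|T\|(B')+o(1)$ in $B'$. Near $\partial B'$ it is a level of $v_\Gamma$ close to $\frac12$. So there it is a graph over $\Gamma$ which vanishes on $\gamma$ and tends smoothly to zero. Cutting off this graph joins it to $\Gamma$ at a cost $o(1)$.
\end{proof}

For balls which miss $\gamma$ the same proof works, with $\theta$ omitted.

\subsection{Proof of Theorem \ref{t:main}}
Let $V$ be as in Proposition \ref{p:DR}. By White's maximum principle \cite{WhM}, the support of a varifold satisfying (i) avoids the points of $\partial\M\setminus\gamma$ where $\partial\M$ is strictly mean convex. Near $\gamma\cap\partial\M$ the boundary regularity of \cite{DR}, which is local, applies unchanged. So fix $p\in\gamma\cap\Int\M$, take $r_p$ small, and let $An$ be as in the proposition.

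\textbf{Step 1: $V^j\in\cS$ in $An$.} Let $T^j$ be a subsequential limit of $\cur{\Gamma^{j,l}}$. Let $B$ be as in (v), and let $B'\subset\subset B$ be a concentric ball of generic radius. Let $T$ be an integral current with $\partial T=\cur\gamma$ and $\spt(T-T^j)\subset B'$. Slicing a small filling of $\cur{\Gamma^{j,l}}-T^j$ along $\partial B'$, we can paste $T$ into $\Gamma^{j,l}$. Along a subsequence, the resulting currents have mass at most
\[
\haus^n(\Gamma^{j,l})-\|V^j\|(B')+\|T\|(B')+o(1).
\]
By Lemma \ref{l:smooth}, (v) and the minimizing property of $\Gamma^{j,l}$, we get $\|V^j\|(B')\le\|T\|(B')$. Taking $T=T^j$ shows that $V^j$ is the varifold of $T^j$ in $B'$. The inequality then says that $T^j$ minimizes area in $B'$. By the interior regularity of minimizers and (iii), $V^j$ is admissible in $An$.

At a point of $\gamma\cap An$, its tangent cone is a book by Corollary \ref{c:cones}. It is also the varifold of an area minimizing current with boundary $\cur\ell$. So it has $k+1$ positively oriented and $k$ negatively oriented pages. A positive and a negative page which are not opposite form a corner, and cutting the corner decreases the mass. Hence either $k=0$, or all the positive pages are opposite to all the negative ones. In both cases the book is standard.

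By Theorem \ref{t:reg}, $V'$ is admissible in $An$ and regular along $\gamma\cap An$.

\textbf{Step 2: $V=V'$ near $p$.} Consider a component $\Gamma$ of the smooth part of $V$ in $B_{r_p}(p)\setminus\gamma$. It is not contained in $\overline{An}$. Otherwise, by (F1) and (F3), its first variation would vanish on the position field of a chart centered at $p$, which is tangent to $\ell$ and has positive tangential divergence. Hence $V=V'$ near some point of $\Gamma$. The set $\Gamma$ remains connected after we remove the singular set of $V'$. By unique continuation, $V'$ contains $\Gamma$ with the same multiplicity. The same holds with $V$ and $V'$ exchanged, and neither gives mass to $\gamma$. So $V=V'$ in $B_{r_p}(p)$.

\textbf{Step 3: the center.} The annulus was arbitrary. So $V$ is stable in $B_{r_p}(p)\setminus\gamma$, and it is regular at all points of $\gamma\cap B_{r_p}(p)$ other than $p$. A limit of the currents $\cur{\Gamma^j}$ gives (A3). Thus $V\in\cS$ in $B_{r_p}(p)$, and Theorem \ref{t:reg} shows that $V$ is regular at $p$ as well.

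This proves (c), and (b) follows. The number of components $\Gamma_i$ is finite by (c) near $\gamma$, and by monotonicity away from $\gamma$. \qed

\section{Competitors: proofs of Corollaries \ref{c:pass} and \ref{c:Q}}\label{s:final}

\subsection{Proof of Corollary \ref{c:pass}}
Let $v_i=v_{\Sigma_i}$ be as in Section \ref{ss:adapted}, with representatives $f_i\in(-\frac12,\frac12]$. Since the hypersurfaces are homologous, $\cur{\Sigma_1}-\cur{\Sigma_0}$ is the boundary of an integer valued function $u$ which vanishes near $\partial\M$. For the right sign, the jumps of $h=f_1-f_0\pm u$ cancel. So $h$ is a real function, smooth in the coordinates of Section \ref{ss:adapted}, and $v_1=v_0+h$.

The maps $v_t=v_0+th$ are adapted. Their levels $\Gamma_t=\{v_t=\frac12\}$ avoid $\partial\M$. They are smooth in a fixed neighborhood of $\gamma$, and smooth everywhere when $t$ is near $0$ or $1$. Perturb $v$ on a compact subset of $(\Int\M\setminus\gamma)\times(0,1)$ so that $(v-\frac12,d_xv)$ is transversal to zero. Then only finitely many singular points occur, all of Morse type. Thus $\{\Gamma_t\}$ is a family from $\Sigma_0$ to $\Sigma_1$. Let $X$ be its homotopy class.

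We use the following theorem of Inauen and Marchese \cite{IM}, which refines \cite{WhS}. There are $\varepsilon_0,c>0$ such that $\mathbf M(T)\ge\haus^n(\Sigma_i)+c\,\varepsilon^2$ for every integral current $T$ homologous to $\Sigma_i$ at flat distance $\varepsilon\le\varepsilon_0$ from it. Every family in $X$ is continuous in the flat norm. So it has a slice at distance exactly $\varepsilon$ from $\Sigma_i$, for a fixed small $\varepsilon>0$ and $i=0,1$. Hence $m_0(X)>\max_i\haus^n(\Sigma_i)=bM_0(X)$, and Theorem \ref{t:main} applies. \qed

\subsection{Proof of Corollary \ref{c:Q}}
(i) Apply Corollary \ref{c:pass} in a large ball.

(ii) By Definition \ref{d:reg}, the set of two-sided points is open and closed in $\gamma$. By the maximum principle, a point of $\spt V$ farthest from the origin lies on $\gamma$ and has $k=0$. So there are no two-sided points. Attach the local pieces $\Sigma$ and $S$ to $\Reg(V)$, keeping them disjoint. This gives a manifold $\hat\Sigma$ with boundary $\gamma$ and a minimal immersion $\iota$ of $\hat\Sigma$, injective over the complement of $\gamma$. A component without boundary would give a compactly supported stationary varifold in $\RR^{n+1}$, which is impossible. So $\hat\Sigma$ is connected. The multiplicity is constant on it, and equals $1$ near the boundary.

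(iii) Consider minimal immersions $\iota$ of compact connected manifolds which embed the boundary onto $\gamma$. Call $\iota$ \emph{touching} if it is injective over the complement of $\gamma$ and maps some interior point to $\gamma$. By (ii), it suffices to prove the following for each $K\in\mathbb N$: the boundaries of touching immersions with area and $|A|$ at most $K$ form a nowhere dense set.

Immersions with these bounds subconverge whenever their boundaries converge. So the property that all of them are nondegenerate is open in $\gamma$, even in the $C^3$ topology. By White's theorem \cite{WhP}, for generic $\gamma$ of class $C^{j,\alpha}$, with any $j\ge3$, every minimal immersion with boundary $\gamma$ is nondegenerate. Hence the property is also dense among smooth $\gamma$. Near a boundary with this property, every immersion with the given bounds belongs to one of finitely many families $\gamma\mapsto\iota_\gamma$ given by the implicit function theorem. It remains to show that, arbitrarily close to any $\gamma$ for which $\iota_\gamma$ is touching, there is an open set of boundaries for which it is not.

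Let $\iota_\gamma(x)=\iota_\gamma(y)$, with $x$ an interior point and $y$ a boundary point. Let $S$ be a small disk around $x$ and $\Sigma$ a much smaller half-disk around $y$. The interior of $\Sigma$ misses $\gamma$, so it lies strictly on one side of $S$. Let $\mathbf n$ be the unit normal of $S$ at $x$ which points to the other side. Move $\gamma$ with velocity $\varphi\,\mathbf n$, where $0\le\varphi\le1$ and $\varphi(y)=1$. The normal velocity of the immersion is a Jacobi field with boundary values bounded by $\varphi$. By nondegeneracy it is given by a Poisson kernel, so its absolute value at $x$ is less than $\frac12$ if $\spt\varphi$ is small. After a short time, $y$ has crossed $S$, while some interior points of $\Sigma$ have not. So the interior of $\Sigma$ meets $S$ outside the new boundary. This persists under small perturbations, and none of these immersions is touching. \qed

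\end{document}
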